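\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ql}{{\overline{\mathbb Q}_\ell}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Gad}{\widehat G_{\mathrm{ad}}}
\newcommand{\LL}{\mathfrak L}

\title{Stability of arbitrary Fargues--Scholze $L$-packets\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

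\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$ of any characteristic. We prove that every irreducible representation of $G(F)$ has a positive coefficient in a finite $\mathbb Z$-linear combination of members of its Fargues--Scholze $L$-packet whose character is a stable distribution. The parameter need not be elliptic. We also prove that excursion operators lie in the stable Bernstein center in positive characteristic. The proofs are local and rest on two further results: one explicit Hecke operator makes every virtual character stable, and Harish-Chandra characters are locally integrable in every characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}

The local Langlands conjecture predicts that the characters in a tempered $L$-packet combine to a stable distribution. Fargues and Scholze \cite{FS} constructed a semisimplified correspondence for all reductive groups, so one can ask for stable distributions carried by their packets. We show that every member of every such packet contributes to one.

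Let $F$ be a non-archimedean local field and $G$ a connected reductive $F$-group. For a semisimple $L$-parameter $\varphi$, let $\Pi^{\FS}_\varphi(G)$ be the set of irreducible smooth representations of $G(F)$ with Fargues--Scholze parameter $\varphi$. The Grothendieck group of finite length representations decomposes as
\[
R(G)=\bigoplus_\varphi R(G)_\varphi,\qquad R(G)_\varphi:=\mathbb Z[\Pi^{\FS}_\varphi(G)].
\]
We write $\Theta_\xi$ for the character of $\xi\in R(G)$. A test function is \emph{unstable} if its strongly regular stable orbital integrals vanish. A distribution is \emph{stable} if it kills all unstable functions.

For elliptic $\varphi$ and $\pi\in\Pi_\varphi^{\FS}(G)$, Fu \cite{Fu} uses the spectral action to form
\[
\pi_0=\mathcal O\bigl(S_\varphi/Z(\widehat G)^\Gamma\bigr)*\pi .
\]
The main theorem of \cite{Fu} says that $\Theta_{\pi_0}$ is constant on elliptic stable classes, and that it is a stable distribution if $F$ has characteristic zero. We remove the restrictions on the parameter, the conjugacy classes and the field.

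\begin{theorem}[Theorem \ref{thm:occurs}, Corollary \ref{cor:Fu}, Theorems \ref{thm:span} and \ref{thm:center}]\label{thm:main}
Let $F$ have any characteristic, and let $\varphi$ be any semisimple $L$-parameter.
\begin{enumerate}
\item For every $\pi\in\Pi_\varphi^{\FS}(G)$ there is $\eta\in R(G)_\varphi$, with positive coefficient at $\pi$, such that $\Theta_\eta$ is a non-zero stable distribution on $G(F)$. If $\pi$ is tempered, $\eta$ can be taken to be a combination of tempered representations.
\item If $\varphi$ is elliptic, Fu's character $\Theta_{\pi_0}$ is a stable distribution on $G(F)$.
\item The $\varphi$-component of a stable virtual character is stable. Every element of the Bernstein center that is constant on Fargues--Scholze packets preserves unstable functions and is a stable distribution.
\end{enumerate}
\end{theorem}

We deduce this from the next two theorems. For strongly regular $g$, let $[[g]]$ be the finite set of $G(F)$-conjugacy classes in its stable class. For a class function $\alpha$, let $\alpha^{\st}(g)$ be the average of $\alpha$ over $[[g]]$.

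\begin{theorem}[Theorem \ref{thm:hecke}]\label{thm:introhecke}
There is an explicit representation $\mathbb V$ of $\Gad$ such that, for every $\xi\in R(G)$, the character of $i_1^*T_{\mathbb V}i_{1!}\xi$ is a stable distribution. On the elliptic set this character equals $\dim(\mathbb V)\,\Theta_\xi^{\st}$.
\end{theorem}

\begin{theorem}[Theorem \ref{thm:L1}]\label{thm:introL1}
For every $F$ and $G$, the character of a complex representation of $G(F)$ of finite length is given by a locally integrable function.
\end{theorem}

\subsection{Sketch of the proof}

A universally locally acyclic (ULA) sheaf $\mathcal A$ on $\Bun_G$ has a characteristic class on the inertia stack. Near the stable class of a strongly regular $t\in T(F)$, that stack is the product of a neighbourhood of $t$ with $\Bun_T$. The class therefore has components $c_\beta(\mathcal A)$ indexed by $\beta\in B(T)=X_*(T)_\Gamma$. We show that
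\[
c_\beta(T_V\mathcal A)=\sum_{\lambda\in X_*(T)}\dim V[\lambda]\;c_{\beta+\bar\lambda}(\mathcal A).
\]
For $\beta$ in the finite group $H_T=\ker(B(T)\to B(G))$, the $c_\beta$ record the character values on $[[t]]$. If $T$ is not elliptic, other $\beta$ also appear, and we do not compute their contributions. Instead we choose $\mathbb V$ so that its weight multiplicities, pushed to $B(T)$, are exactly $H_T$-invariant for every $T$. The left side is then constant on $H_T$, whatever the unknown terms are.

For Theorem \ref{thm:introL1}, we approximate the character by fixed point sums $\theta_n$ over balls of radius $n$ in the building. The difference $\theta_{n+1}-\theta_n$ is supported where the discriminant is exponentially small in $n$. This set takes up an exponentially small proportion of the stabilizer of each cell, and the number of orbits of cells in the ball is polynomial in $n$. Hence $\theta_n$ converges in $L^1$. The argument never sums over conjugacy classes of tori, of which there may be infinitely many.

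Local integrability gives the elliptic orthogonality relations. These and Theorem \ref{thm:introhecke} express the relevant coefficient in Theorem \ref{thm:main}(1) as a squared norm. A congruence for orbital integrals near the identity shows that this norm is non-zero.

\subsection{Comments on Theorem \ref{thm:main}}

Besides \cite{Fu}, the closest results are the endoscopic decomposition of elliptic packets by Kazhdan--Varshavsky \cite{KV} and Hansen's theorem on the stable Bernstein center \cite{Han}. Both assume characteristic zero. Both pass from elliptic to arbitrary elements through Arthur's work \cite{Art}, which uses global methods. In characteristic zero, part (2) is Fu's theorem, part (3) is essentially Hansen's, and part (1) can also be derived from \cite{Han} and \cite{Art}. For such fields our contribution is a local proof, together with Theorem \ref{thm:introhecke} away from the elliptic set. In positive characteristic, all three parts are new for general $G$, as far as we know. We do not address the endoscopic refinement, nor whether the packets are non-empty or finite.

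The idea of obtaining stability by averaging with Hecke operators of highest weight a multiple of $\rho$ comes from \cite{Fu}, where the equi-distribution is asymptotic. The limit was avoided for elliptic elements in \cite{KV}. The trace formalism, the elliptic character formula and the reduction to integral representations are due to Hansen--Kaletha--Weinstein \cite{HKW}. For $p$-adic $F$, Gulotta \cite{Gul} showed that the strongly regular inertia of each stratum of $\Bun_G$ is open, which is close to our Lemma \ref{lem:inertia}, and computed non-elliptic traces in special cases.

Theorem \ref{thm:introL1} is due to Harish-Chandra in characteristic zero \cite{HC99}. In positive characteristic there are results for large $p$ \cite{CGH}, under hypotheses that include $p\nmid|W|$ \cite{Tsa}, and for cuspidal representations of $\mathrm{GL}_n$ \cite{AAGKS}. See \cite{AGKS} for the earlier work of Rodier and Lemaire in type $A$. Truncation on the building goes back to Korman \cite{Kor} and Meyer--Solleveld \cite{MS10,MS12}. Lemma \ref{lem:exhaust} is of a kind found in \cite{MS12,BKV}, and Lemma \ref{lem:stationary} quantifies Harish-Chandra's submersion principle \cite{HC81}. The step that we have not seen elsewhere is the integration over stabilizers of cells. Subsections \ref{sec:pairing} and \ref{sec:center} use the methods of \cite{Kaz,SS}.

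\section{Basic notions}

Let $\mathcal O$, $\varpi$ and $v$ be the ring of integers, a uniformizer and the valuation of $F$. Its residue field has order $q$ and characteristic $p$, and $\Gamma$ is its absolute Galois group. Fix $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$, and take $\sqrt q>0$.

Let $W$ be the absolute Weyl group and $\widehat\Phi$ the set of roots of $\widehat G$. Let $Z$ be the group of $F$-points of the maximal split central torus of $G$. By a central character we mean a character of $Z$. Let $D\in F[G]$ be the Weyl discriminant, whose non-vanishing locus is the regular semisimple set. We write $G(F)_{\el}\subseteq G(F)_{\sr}$ for the elliptic strongly regular and the strongly regular elements. Parabolic induction $i_M^G$ and Jacquet functors $r_P$ are normalized. Averaging over a compact group $K$ is denoted by $e_K$.

\subsection{The Kottwitz set}

For any $F$ we have $B(T)\cong X_*(T)_\Gamma$ for tori and $B(G)_{\mathrm{basic}}\cong\pi_1(G)_\Gamma$. Moreover $H^1(F,G)\subseteq B(G)$ is the subset with trivial Newton point \cite{Kot}. Fix a finite Galois extension $F'/F$ that splits $G$, and put $n_G:=|W|\,[F':F]$.

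\begin{lemma}\label{lem:HT}
Let $T\subseteq G$ be a maximal torus and $M$ the centralizer of its maximal split subtorus. Then $H_T:=\ker(B(T)\to B(G))$ is the subgroup of $X_*(T)_\Gamma$ generated by the coroots of $M$. It is finite and killed by $n_G$.
\end{lemma}

\begin{proof}
The coroots generate $H':=\ker(X_*(T)_\Gamma\to\pi_1(M)_\Gamma)$. As $T$ is elliptic in $M$, the group $H'$ is finite and $B(T)$ maps into $B(M)_{\mathrm{basic}}$. Thus $H'=\ker(B(T)\to B(M))\subseteq H_T$. Conversely, an element of $H_T$ has trivial Newton point, so it lies in $H^1(F,T)$. It dies in $H^1(F,M)$, because $H^1(F,M)\to H^1(F,G)$ is injective for a Levi subgroup. Finally, $\Gamma$ acts on $X_*(T)$ through a group of order dividing $n_G$, and this order kills the torsion in the coinvariants.
\end{proof}

\subsection{Recollections on Fargues--Scholze}

Let $\Lambda$ be a $\mathbb Z_\ell[\sqrt q]$-algebra and $i_1:[*/G(F)]\to\Bun_G$ the open stratum of trivial bundles. For a representation $V=\bigoplus V_\mu$ of $\widehat G$ we use the integral form whose Satake sheaf $\mathcal S_V$ is the sum of the standard perverse sheaves ${}^pj_{\mu!}\Lambda[\dim\mathrm{Gr}_\mu]$. The following facts hold for every $F$ \cite[\S\S VII.7, IX.2, IX.5 and Theorem IX.0.5]{FS}.

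\begin{itemize}
\item[(F1)] If a complex $\rho$ of smooth representations is admissible, meaning that $\rho^K$ is perfect for all open pro-$p$ subgroups $K$, then $i_{1!}\rho$ is ULA. The functor $i_1^*$ sends ULA objects to admissible complexes. Both functors preserve compact objects.
\item[(F2)] The Hecke operator $T_V$ on $D_{\mathrm{lis}}(\Bun_G,\Lambda)$ preserves ULA objects and compact objects. It commutes with extension of scalars and with excursion operators.
\item[(F3)] The parameter of $\pi$ determines its central character and the parameters of its unramified twists. The parameter of a subquotient of $i_M^G\sigma$ depends only on that of $\sigma$.
\end{itemize}

Hence $\pi\mapsto[i_1^*T_Vi_{1!}\pi]$ defines an endomorphism of $R(G)$ that preserves each $R(G)_\varphi$. We denote it again by $T_V$.

\subsection{Harish-Chandra characters}

In any characteristic, $\Theta_\xi$ is a locally constant function on the regular semisimple set (see \cite{MS12}). We call $\xi\in R(G)_{\mathbb C}$ \emph{stable} if this function is constant on stable classes in $G(F)_{\sr}$. Corollary \ref{cor:stable} compares this with stability of the distribution.

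Let $R_{\ind}\subseteq R(G)_{\mathbb C}$ be spanned by the representations induced from proper Levi subgroups. Their characters vanish on $G(F)_{\el}$. We use the following facts, none of which requires characteristic zero.

\begin{itemize}
\item[(H1)] (Density theorem \cite{Kaz,HL}.) A test function with trace zero on all irreducible representations has vanishing regular semisimple orbital integrals. Applying this to constant terms, a function with trace zero on $R_{\ind}$ has vanishing orbital integrals on $G(F)_{\sr}\setminus G(F)_{\el}$. The same holds with a fixed central character.
\item[(H2)] (\cite{BDK}.) The part of $R(G)_{\mathbb C}/R_{\ind}$ with given Bernstein component and central character is finite-dimensional. By the trace Paley--Wiener theorem, if $\xi\notin R_{\ind}$ has a central character, some test function has trace zero on $R_{\ind}$ and non-zero trace on $\xi$. There are rational numbers $c_P$, indexed by the proper standard parabolic subgroups $P=MN$, such that $\xi=\sum_Pc_P\,i_M^Gr_P\xi$ for all $\xi\in R_{\ind}$.
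\item[(H3)] (Langlands classification.) A basis of $R(G)$ is given by the standard modules $i_{M_\nu}^G(\tau\otimes\nu)$. Here $\nu$ is a dominant real exponent, $P_\nu=M_\nu N_\nu$ is the standard parabolic subgroup it defines, and $\tau$ is irreducible tempered. The Langlands quotient attached to $(\tau,\nu)$ has multiplicity $\delta_{\tau\tau'}$ in $i_{M_\nu}^G(\tau'\otimes\nu)$.
\item[(H4)] $R(G)$ is spanned by the $i_M^G(\sigma\otimes\psi)$, where $\psi$ is unramified and $\sigma$ has an admissible lattice over the integers $\mathcal O_E$ of a finite extension $E/\mathbb Q_\ell$. This is Dat's Langlands classification for the $\ell$-adic absolute value \cite{Dat}; compare \cite[Appendix C]{HKW}. Representations that are tempered for this absolute value have bounded matrix coefficients, and hence lattices.
\end{itemize}

The \emph{tempered part} $\xi^t$ of $\xi$ is the sum of the terms with $\nu=0$ in its expansion in standard modules. The constituents of a standard module share a cuspidal support. So $\xi\mapsto\xi^t$ preserves central characters and each $R(G)_\varphi$. If $\xi$ has a unitary central character, then $\xi-\xi^t\in R_{\ind}$.

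The next lemma is well known in characteristic zero.

\begin{lemma}\label{lem:operations}
\begin{enumerate}
\item Parabolic induction preserves stability.
\item If $\xi$ is stable, so is the component of $r_P\xi$ with any given central character.
\item If $\xi$ is stable, so is $\xi^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By van Dijk's formula, $|D(g)|^{1/2}\Theta_{i_M^G\sigma}(g)$ is a sum over the conjugates of $P$ that are defined over $F$ and contain $g$. The summand is $|D_M|^{1/2}\Theta_\sigma$ at the image of $g$ in the Levi quotient. These parabolic subgroups are defined by $F$-rational cocharacters of the centralizer of $g$. A stable conjugation from $g$ to $g'$ therefore matches the two index sets, and corresponding images are stably conjugate in $M$.

(2) Let $m,m'\in M(F)_{\sr}$ be stably conjugate in $M$. Let $z$ be an element of the split center of $M$ that strictly contracts $N$. For $k\gg0$, the elements $mz^k$ and $m'z^k$ are strongly regular and stably conjugate in $G$, and at both of them $\Theta_\xi=\delta_P^{1/2}\Theta_{r_P\xi}$ by \cite{Cas}. Writing $\Theta_\omega$ for the components of $\Theta_{r_P\xi}$, we get
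\[
\sum_\omega\omega(z)^k\bigl(\Theta_\omega(m)-\Theta_\omega(m')\bigr)=0
\]
for $k\gg0$, and hence for $k=0$. Now translate $m$ and $m'$ by the split center and use the linear independence of the $\omega$.

(3) Write $\xi=\sum_\nu i_{M_\nu}^G(\tau_\nu\otimes\nu)$ with $\tau_\nu$ virtual tempered. Choose $\nu\neq0$ with $\tau_\nu\ne0$ and of maximal length for a Weyl-invariant inner product. Consider the part of $r_{\overline P_\nu}\xi$ with real central exponent $\nu$.

By the geometric lemma and Casselman's criterion, the exponents coming from the term $\nu'$ are projections of $w\nu'+\epsilon$, where $w$ is a Weyl element and $\langle\epsilon,\nu\rangle\le0$. Such an exponent equals $\nu$ only if $|\nu|^2\le\langle w\nu',\nu\rangle$. This forces $w\nu'=\nu$, so $\nu'=\nu$ and $w$ lies in the Weyl group of $M_\nu$. The part in question is thus $\tau_\nu\otimes\nu$, and it is stable by (2). Subtract its induction from $\xi$ and repeat.
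\end{proof}

\subsection{Recollections on Hansen--Kaletha--Weinstein}\label{sec:HKW}

Let $S=\operatorname{Spd}\widehat{\overline F}$ and $\Lambda=\mathcal O_E/\ell^k$. All stacks in this subsection and in Subsection \ref{sec:inertia} are over $S$, and we use the six functors of \cite{GHW}. Write $\In(X)=X\times_{X\times_SX}X$ for the inertia stack and $K$ for dualizing complexes. A ULA complex $\mathcal A$ on $X$ has a characteristic class $\cc(\mathcal A)\in H^0(\In(X),K)$. The following properties are established in \cite[\S4]{HKW}. That section concerns general v-stacks and does not involve $F$.

\begin{itemize}
\item[(C1)] The class $\cc$ commutes with open restriction and proper pushforward.
\item[(C2)] Let a unimodular locally pro-$p$ group $H$ act on a locally profinite set $X$. A Haar measure identifies $H^0([X/H],K)$ with the invariant linear forms on $C_c^\infty(X,\Lambda)$. For an admissible complex $\rho$ on $[S/H]$, the class $\cc(\rho)$ is the form $f\mapsto\tr(f\mid\rho)$.
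\item[(C3)] (K\"unneth formula.) Let $L$ be a cohomologically smooth group diamond and $BL=[S/L]$. Then $K_{\In(BL)}\cong\Lambda$ canonically. Let $X_1,X_2$ be stacks over $BL$ with complexes $\mathcal A_i$ that are ULA over $S$. Then $\mathcal A_1\boxtimes\mathcal A_2$ on $X_1\times_{BL}X_2$ is ULA, and its class is the product over $\In(BL)$ of the $\cc(\mathcal A_i)$. Where $\In(X_2)\to\In(BL)$ is \'etale, $\cc(\mathcal A_2)$ is a locally constant function, and the product is this function times the pullback of $\cc(\mathcal A_1)$.
\item[(C4)] If $X_2=[Y/L]$, then $\cc(\mathcal A_2)$ specializes at $l\in L(S)$ to the Lefschetz--Verdier local terms of $l$ acting on $(Y,\mathcal A_2)$.
\end{itemize}

Let $V$ be a self-dual representation of $\Gad$. Self-duality makes the sign conventions for modifications irrelevant. Let $Y\subseteq\mathrm{Gr}_{G,S}$ be the support of $\mathcal S_V$, and choose a truncated loop group $L=L^+_mG$ such that $\mathcal S_V$ descends to $[Y/L]$. The bounded Hecke stack
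\[
\mathcal H=\Bun_G\times_{BL}[Y/L]
\]
has two proper maps $h_1,h_2$ to $\Bun_G$, where $h_1$ is the projection. We have $T_V\mathcal A=h_{2*}(\mathcal A\boxtimes\mathcal S_V)$ by \cite[\S IX.2]{FS}. Let $L_{\sr}\subseteq L$ be the locus with strongly regular reduction.

\begin{lemma}\label{lem:local}
Over $[L_{\sr}/L]$, the map $\In([Y/L])\to\In(BL)$ is finite \'etale. There $\cc(\mathcal S_V)$ takes the value $\dim V[\lambda]$ at a fixed point lying in the Schubert cell of $\lambda$.
\end{lemma}

\begin{proof}
In characteristic zero this is the main result of \cite[\S5]{HKW}. The sign in that result is the parity of the dimension of the cell, and this dimension is even for $\lambda$ in the coroot lattice.

In characteristic $p$ we follow the same proof, which simplifies. Here $B^+_{\mathrm{dR}}(R)=R[[\zeta]]$, and $G$ splits over $\widehat{\overline F}[[\zeta]]$. So $L$, $Y$ and $\mathcal S_V$ are obtained by analytification from the usual jet group, Schubert varieties and standard sheaves of the split form $G_0$ over $\overline{\mathbb F}_q$. Let $T_0N_0$ be a Borel subgroup of $G_0$.

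\'Etale locally, a point of $L_{\sr}$ is conjugate to a point $t$ of $(L_m^+T_0)_{\sr}$. By the Iwasawa decomposition, a geometric point of $Y$ is represented by $\zeta^\lambda u$ with $u\in LN_0$. It is fixed by $t$ exactly when $u^{-1}tut^{-1}\in L^+N_0$. Since all $1-\alpha(t)$ are units, induction on the height of roots shows that this means $u\in L^+N_0$. The fixed locus therefore consists of the sections $\zeta^\lambda$, which proves the first claim.

The space $(L_m^+T_0)_{\sr}$ is connected. By (C4), the required value is thus the local term at $\zeta^\lambda$ of any one strongly regular $t\in T_0(\overline{\mathbb F}_q)$. Local terms are compatible with base change and with the passage from perfect schemes to diamonds \cite[\S5]{HKW}, so we may compute on the scheme. As $t$ has finite order prime to $p$, its local term at an isolated fixed point is its trace on the stalk \cite{Var}. This trace lifts to $\mathbb Z_\ell$. As $T_0$ is connected, it equals the Euler characteristic of the stalk, which is $\dim V[\lambda]$ by \cite{Lus}.
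\end{proof}

\section{Local integrability of $\Theta_\pi$}

Let $\pi$ be an irreducible complex representation and $\mathcal B$ the reduced building of $G(F)$. Fix $o\in\mathcal B$ and an element $g_0$ of its stabilizer $G_o$. In this section $C$ and $\varepsilon$ denote positive constants that depend only on $\pi$, $o$ and $g_0$, and may change from line to line.

\subsection{Lemmas from Bruhat--Tits theory}

Let $\mathcal G$ be the parahoric group scheme at $o$ and $\LL=\operatorname{Lie}\mathcal G$. For $a\ge1$ put $J_a=\ker(\mathcal G(\mathcal O)\to\mathcal G(\mathcal O/\varpi^a))$. We will study $\Theta_\pi$ on $\Omega:=g_0J_1$, with $\vol(\Omega)=1$.

The $J_a$ are normal in $G_o$ and satisfy $[J_a,J_b]\subseteq J_{a+b}$. For $a\le b\le2a$ there is a $G_o$-equivariant isomorphism
\begin{equation}\label{eq:MP}
J_a/J_b\cong\varpi^a\LL/\varpi^b\LL .
\end{equation}
For a parabolic subgroup $P$, it maps $P(F)\cap J_a$ onto the image of $\varpi^a(\LL\cap\mathfrak p)$. Indeed, $P$ is defined by a cocharacter of a split torus whose apartment contains $o$. This cocharacter extends to $\mathcal G$ and defines a smooth subgroup with Lie algebra $\LL\cap\mathfrak p$ \cite[Proposition 2.1.8]{CGP}.

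For a cell $c$ of $\mathcal B$, let $U_c=U_c^{(e)}$ be the group of Schneider--Stuhler \cite[\S I.2]{SS}. We fix $e$ so large that $\pi$ is spanned by the $\pi^{U_x}$ for vertices $x$. Suppose that $o$ and a vertex $x$ lie in the apartment of a maximal split torus $A$. Then $U_x$ is the product, in any order, of its intersections with $Z_G(A)$ and with the root groups $U_\alpha$ of the reduced roots. The first factor is independent of $x$. The factor $U_x\cap U_\alpha$ is an increasing function of $\alpha(x-o)$, and it lies in $J_m$ when $\alpha(x-o)\le-Cm$.

The closed sectors $\mathcal C$ with tip $o$ cover $\mathcal B$ and form finitely many $J_1$-orbits. Let $P_{\mathcal C}$ be the minimal parabolic subgroup whose roots are non-negative on $\mathcal C-o$. By the above, there is $a_0\geq1$ such that, for every $\mathcal C$, the group
\[
Q_{\mathcal C}:=P_{\mathcal C}(F)\cap J_{a_0}
\]
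fixes $\mathcal C$ pointwise and lies in $U_x$ for all vertices $x\in\mathcal C$. In particular, the spaces $\pi^{Q_{\mathcal C}}$ span $\pi$, and every cell is stabilized by some $Q_{\mathcal C}$.

\begin{lemma}\label{lem:balls}
For large $n$ there are increasing finite convex $G_o$-stable subcomplexes $\Sigma_n\subseteq\mathcal B$ such that $\Sigma_n$ contains the ball of radius $n/C$ about $o$, and $J_1$ has at most $Cn^{\dim\mathcal B}$ orbits on its cells.
\end{lemma}

\begin{proof}
The walls of an apartment are given by $\alpha(x-s)\in\mathbb Z$, where $s$ is a special vertex and $\alpha$ runs over a reduced root system. Put $\dist(x,y)=\max_\alpha|\alpha(x-y)|$, computed in any apartment containing $x$ and $y$. This is an invariant metric, equivalent to the usual one, and retractions onto apartments do not increase it.

The function $\dist(s,\cdot)$ is convex. To see this, let $z\in[x,y]$, and choose an alcove with $z$ in its closure inside an apartment containing $[x,y]$. Retract from this alcove onto an apartment containing it and $s$. The retraction fixes $s$ and $z$ and is affine on $[x,y]$, so the claim follows from convexity of a norm.

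The ball of integer radius $n$ about a special vertex is therefore a finite convex subcomplex. Let $\Sigma_n$ be the intersection of these balls over one $G_o$-orbit of special vertices, which is finite. It lies between the balls of radii $n-C$ and $n+C$ about $o$. Each sector meets $O(n^{\dim\mathcal B})$ of its cells, which gives the last claim.
\end{proof}

Put $\pi_{\le n}=\sum_{x\in\Sigma_n}\pi^{U_x}$, where $x$ runs over vertices. This is a finite-dimensional representation of $G_o$. Let $\theta_n$ be its character. By \cite[Theorem 2.4]{MS10}, the cellular chain complex of the convex complex $\Sigma_n$ with coefficients $c\mapsto\pi^{U_c}$ is a resolution of $\pi_{\le n}$. Hence
\begin{equation}\label{eq:MS}
\theta_n(g)=\sum_{c\subseteq\Sigma_n,\ gc=c}(-1)^{\dim c}\epsilon_c(g)\tr(g\mid\pi^{U_c}),
\end{equation}
where $\epsilon_c$ is the orientation character of the stabilizer $G_c$.

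The summands are bounded uniformly in $c$ and $g\in\Omega$. Indeed, $\dim\pi^{U_c}$ is bounded. Moreover there are $k\geq1$ and $z\in Z$ with $g^k\in zJ_1$ for all $g\in\Omega$, which fixes the absolute value of the eigenvalues.

\begin{lemma}\label{lem:exhaust}
We have $\pi^{J_m}\subseteq\pi_{\le n}$ whenever $n\ge Cm$.
\end{lemma}

\begin{proof}
The space $\pi^{J_m}$ is spanned by the $e_{J_m}\pi^{U_x}$. Let $x$ be a vertex in a sector $\mathcal C$, and suppose $\alpha(x-o)>C_1m$ for a simple root $\alpha$, where $C_1$ is a large constant. Let $P=MN\supseteq P_{\mathcal C}$ be the maximal parabolic subgroup attached to $\alpha$. Put $x'=x-\omega$, where $\omega$ is a fixed positive multiple of the fundamental coweight of $\alpha$ that is a translation by an element of $A(F)$.

Then $x'$ is a vertex of $\mathcal C$. The description of the root factors gives
\[
U_{x'}\cap P(F)\subseteq U_x,\qquad U_{x'}\cap\overline N(F)\subseteq J_m .
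\]
For $w\in\pi^{U_x}$ we get $e_{U_{x'}}w=e_{U_{x'}\cap\overline N(F)}w$, and so $e_{J_m}w=e_{J_m}e_{U_{x'}}w$. Thus $e_{J_m}\pi^{U_x}\subseteq e_{J_m}\pi^{U_{x'}}$.

After finitely many steps all simple roots are at most $C_1m$ on $x-o$, so that $x\in\Sigma_n$. The lemma follows because $\pi_{\le n}$ is $J_m$-stable.
\end{proof}

\subsection{Lemmas about the discriminant}

\begin{lemma}\label{lem:algebraic}
Let $P$ be a parabolic subgroup of $G_{\overline F}$ and $g\in G(\overline F)$.
\begin{enumerate}
\item If $D(g)\ne0$, then $(\Ad g^{-1}-1)\mathfrak g+\mathfrak p=\mathfrak g$.
\item $D$ does not vanish identically on $gP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $P=B$ is a Borel subgroup.

(1) Let $T$ be the maximal torus containing $g$. The image of $\Ad g^{-1}-1$ is the sum of the root spaces of $T$, so a linear form $\phi$ that kills it is fixed by $T$. For a Borel subgroup $TN'$, the orbit $TN'\phi=N'\phi$ is closed, being an orbit of a unipotent group on an affine variety. Hence $G\phi$ is closed. If $\phi$ also kills $\mathfrak b$, a cocharacter contracts it to $0$. So $\phi=0$.

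(2) Take $\gamma\in B$ with $D(\gamma)\ne0$. By (1), the map $G\to G/B$, $x\mapsto x\gamma x^{-1}B$, is smooth. Its image is open and $B$-stable. It contains the base point, which lies in the closure of every $B$-orbit. So the map is onto, and $gB$ contains a conjugate of $\gamma$.
\end{proof}

Note that $v(D(g))\ge0$ on $\Omega$, because $\Ad g$ preserves $\LL$.

\begin{lemma}\label{lem:stationary}
If $g\in\Omega$ and $n\ge C(1+v(D(g)))$, then $\theta_{n+1}(g)=\theta_n(g)$.
\end{lemma}

\begin{proof}
Fix a sector $\mathcal C$ and put $P=P_{\mathcal C}$. By Lemma \ref{lem:algebraic}(1) and the Nullstellensatz, a power of $D$ lies in the ideal of $F[G]$ generated by the maximal minors of $\Ad g^{-1}-1:\mathfrak g\to\mathfrak g/\mathfrak p$. Regular functions are bounded on $\Omega$. Cramer's rule therefore gives an integer $0\le d\le C(1+v(D(g)))$, depending only on $v(D(g))$, with
\begin{equation}\label{eq:lattice}
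\varpi^d\LL\subseteq(\Ad g^{-1}-1)\LL+(\LL\cap\mathfrak p).
\end{equation}
Conjugation by $J_1$ preserves $\Omega$, $\LL$ and $D$, so we can use the same $d$ for all sectors.

Put $m=2d+1+a_0$. For $w\in\pi^{Q_{\mathcal C}}$ we claim that
\[
w':=\int_{J_{d+1}}\pi(ygy^{-1})w\,dy
\]
is fixed by $J_m$. Let $k\ge m$ and $u\in J_k$. Apply \eqref{eq:lattice} to the class of $g^{-1}ug$, using \eqref{eq:MP} with $(a,b)=(k-d,k+1)$. We obtain $y_0\in J_{k-d}\subseteq J_{d+1}$ and $h\in P(F)\cap J_{k-d}\subseteq Q_{\mathcal C}$ with
\[
ug\equiv y_0gy_0^{-1}h\pmod{J_{k+1}}.
\]
Every $y\in J_{d+1}$ commutes with $u$ and $h$ modulo $J_{k+1}$. Therefore
\[
u\,ygy^{-1}\equiv(yy_0)\,g\,(yy_0)^{-1}h\pmod{J_{k+1}}.
\]
Applying this to $w$ and integrating over $y$ gives $e_{J_{k+1}}\pi(u)w'=e_{J_{k+1}}w'$. Averaging over $u$ gives $e_{J_k}w'=e_{J_{k+1}}w'$. This holds for all $k\ge m$ and $w'$ is smooth, so the claim follows.

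The claim applies equally to each $J_1$-conjugate of $g$. Let $A_g$ be the average of $\pi(ygy^{-1})$ over $y\in J_1$. Since the $\pi^{Q_{\mathcal C}}$ span $\pi$, the image of $A_g$ lies in $\pi^{J_m}$. For $n\ge Cm$, Lemma \ref{lem:exhaust} shows that $A_g$ is zero on $\pi_{\le n+1}/\pi_{\le n}$. Its trace on this quotient is $\theta_{n+1}(g)-\theta_n(g)$.
\end{proof}

\begin{lemma}\label{lem:small}
For all $g\in\Omega$, all sectors $\mathcal C$ and all real $r$, the proportion of $h\in Q_{\mathcal C}$ with $v(D(gh))\ge r$ is at most $Cq^{-\varepsilon r}$.
\end{lemma}

\begin{proof}
Conjugating by $J_1$, we may fix $\mathcal C$. By compactness we may work near a point $(g_1,h_1)$ of the analytic manifold $\Omega\times Q_{\mathcal C}$, and we may assume $D(g_1h_1)=0$.

The group $P_{\mathcal C}$ is smooth and connected. By Lemma \ref{lem:algebraic}(2), the power series of $h\mapsto D(g_1h)$ at $h_1$ is therefore non-zero. Since $F$ is infinite, there are coordinates $(y_1,y')$ at $h_1$ in which it is non-zero on the $y_1$-axis. By the Weierstrass preparation theorem, near $(g_1,h_1)$ the function $D(gh)$ is a unit times a monic polynomial in $y_1$, of some degree $k$, with coefficients analytic in $(g,y')$.

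If a monic polynomial of degree $k$ has absolute value at most $\delta$ at $y_1$, then $y_1$ is within $\delta^{1/k}$ of one of its roots. Such $y_1\in F$ form a set of measure $O(\delta^{1/k})$, uniformly in the polynomial. Now integrate over $y'$.
\end{proof}

\subsection{Convergence of the truncated characters}

\begin{theorem}\label{thm:L1}
The character of a complex representation of $G(F)$ of finite length is given by a locally integrable function.
\end{theorem}

\begin{proof}
We may assume that $\pi$ is irreducible. We work near $g_0\in G(F)$.

Suppose first that $g_0$ is compact modulo the center. It then fixes some $o\in\mathcal B$, and we use the notation above. For a cell $c$, the set $\Omega_c=\{g\in\Omega:gc=c\}$ is either empty or a coset of the stabilizer of $c$ in $J_1$. So it has volume at most $|J_1c|^{-1}$, and it is a union of cosets $gQ_{\mathcal C}$ for a suitable sector $\mathcal C$. Lemma \ref{lem:small} gives
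\[
\vol\{g\in\Omega_c:v(D(g))\ge r\}\le Cq^{-\varepsilon r}\,|J_1c|^{-1}.
\]
By Lemma \ref{lem:stationary}, $\theta_{n+1}-\theta_n$ is supported where $v(D(g))\ge n/C-1$. Using \eqref{eq:MS} and Lemma \ref{lem:balls}, we obtain
\[
\int_\Omega|\theta_{n+1}-\theta_n|\le Cq^{-\varepsilon n}\sum_{c\subseteq\Sigma_{n+1}}|J_1c|^{-1}\le Cq^{-\varepsilon n}n^{\dim\mathcal B}.
\]
Thus $\theta_n$ converges in $L^1(\Omega)$. If $f$ is a test function supported in $\Omega$, then $\pi(f)$ has image in $\pi_{\le n}$ for large $n$, so $\tr\pi(f)=\int f\theta_n$. The limit therefore represents $\Theta_\pi$ on $\Omega$.

Now let $g_0$ be arbitrary. By \cite{Del} there is a parabolic subgroup $P=MN$ such that $g_0$ lies in $M(F)$, is compact modulo the center of $M$, and strictly contracts $N$, while $g_0^{-1}$ strictly contracts $\overline N$. Choose $o\in\mathcal B$ in an apartment of $M$ so that its image in the reduced building of $M$ is fixed by $g_0$. Then $g_0$ translates $o$ in a direction central in $M$.

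The groups $J_n$ have Iwahori factorizations $J_n^-J_n^MJ_n^+$. Each $m\in g_0J_1^M$ normalizes $J_n^M$, strictly contracts $N$, and satisfies $mJ_n^+m^{-1}\subseteq J_n^+$ and $m^{-1}J_n^-m\subseteq J_n^-$. Let $\pi_N$ be the unnormalized Jacquet module. As in \cite{Cas}, the surjection $\pi^{J_n}\to\pi_N^{J_n^M}$ intertwines $e_{J_n}me_{J_n}$ with $m$, and $e_{J_n}me_{J_n}$ is nilpotent on its kernel. Put $\Theta_n(g)=\tr\pi(ge_{J_n})$. Since $J_n$ is normal in $J_1$, we get
\[
\Theta_n(ymy^{-1})=\tr\pi_N(me_{J_n^M})\qquad(y\in J_1,\ m\in g_0J_1^M).
\]
By the first case, applied to $M$, the character of $\pi_N$ is integrable on $g_0J_1^M$. The right side is its average over $mJ_n^M$, and so converges in $L^1(g_0J_1^M)$.

The map $(y,m)\mapsto ymy^{-1}$ is a submersion at $(1,g_0)$, because $\Ad g_0-1$ is invertible on $\mathfrak n\oplus\overline{\mathfrak n}$. Hence $\Theta_n$ converges in $L^1$ on a neighbourhood of $g_0$. It also converges to $\Theta_\pi$ as a distribution.
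\end{proof}

\begin{corollary}\label{cor:stable}
An element $\xi\in R(G)_{\mathbb C}$ is stable if and only if $\Theta_\xi$ is a stable distribution. If $\xi\ne0$, then $\Theta_\xi$ is non-zero on $G(F)_{\sr}$.
\end{corollary}

\begin{proof}
The complement of $G(F)_{\sr}$ has measure zero. By Theorem \ref{thm:L1}, the Weyl integration formula writes $\Theta_\xi(f)$ as an absolutely convergent integral of $\Theta_\xi$ against the strongly regular orbital integrals of $f$. If $\xi$ is stable, we group the classes into stable classes, and the integral vanishes for unstable $f$. For the converse, use unstable functions supported near two stably conjugate classes. The last claim follows from linear independence of characters.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Hecke operators on the strongly regular locus}\label{sec:inertia}

We use the notation of Subsection \ref{sec:HKW}. Let $\chi:G\to\mathfrak c=G/\!/G$ be the adjoint quotient. The global functions on a relative Fargues--Fontaine curve are the continuous $F$-valued functions on its base. Applying $\chi$ to an automorphism of a $G$-bundle therefore defines a map $\In(\Bun_G)\to\underline{\mathfrak c(F)}$.

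Let $T\subseteq G$ be any maximal torus. The map $T_{\sr}\to\mathfrak c$ is \'etale. Let $U\subseteq T_{\sr}(F)$ be a compact open set on which $\chi$ is injective. A subscript $U$ denotes the open substack lying over $\chi(U)$. On $\In(\mathcal H)$ the two maps to $\underline{\mathfrak c(F)}$ coincide, since the two automorphisms agree away from the point of modification.

\begin{lemma}\label{lem:inertia}
There are isomorphisms
\[
\In(\Bun_G)_U\cong\underline U\times\Bun_T,\qquad
\In(\mathcal H)_U\cong\coprod_\lambda\underline U\times\Bun_T,
\]
where $\lambda$ runs over the cocharacters of $T$ whose Schubert cell lies in $Y$. On the component $\lambda$, the map $\In(h_2)$ is the identity, and $\In(h_1)$ is the twist by a $T$-bundle of class $\bar\lambda\in B(T)$.
\end{lemma}

\begin{proof}
Conjugation gives an isomorphism $G/T\times T_{\sr}\cong G\times_{\mathfrak c}T_{\sr}$. Dividing by $G$, we get
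\[
[G/G]\times_{\mathfrak c}T_{\sr}\cong T_{\sr}\times BT.
\]
So, on any $F$-scheme with a point $t$ of $T_{\sr}$, the $G$-bundles with an automorphism of invariant $\chi(t)$ are equivalent to the $T$-bundles. Apply this to the schematic Fargues--Fontaine curve over an affinoid base, using $\underline U\cong\underline{\chi(U)}$. This gives the first isomorphism.

Apply it also to the complement of the divisor of modification. It shows that a modification commuting with the automorphisms comes from a unique modification of $T$-bundles. Over $S$, the latter have a locally constant type $\lambda\in X_*(T)$. They are twists by the corresponding modification of the trivial $T$-bundle, whose class is $\bar\lambda$ for a suitable sign convention \cite[\S III.2]{FS}. The induced modification of $G$-bundles lies in the Schubert cell of $\pm\lambda$.
\end{proof}

We have $\Bun_T=\coprod_{\beta\in B(T)}[S/T(F)]$. Twisting by a bundle of class $\beta$ gives an open immersion
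\[
\iota_\beta:\underline U\times[S/T(F)]\longrightarrow\In(\Bun_G).
\]
Up to isomorphism it depends only on $\beta$, since $S$ is a geometric point. Its image lies over the trivial stratum exactly when $\beta\in H_T$. In that case, a trivialization of the induced $G$-bundle gives an $F$-embedding $j_\beta:T\to G$ that is stably conjugate to the inclusion, and $\iota_\beta$ is the map to $[G(F)/G(F)]$ induced by $j_\beta$. Taking points in Lemma \ref{lem:inertia}, we see that $\beta\mapsto j_\beta(t)$ is a bijection $H_T\to[[t]]$.

Put
\[
[V]_T:=\sum_{\lambda\in X_*(T)}\dim V[\lambda]\,e^{\bar\lambda}\in\mathbb Z[B(T)].
\]

\begin{proposition}\label{prop:relation}
Let $V$ be a self-dual representation of $\Gad$. Suppose that $a=\sum a_\beta e^\beta$ and $a'=\sum a'_\beta e^\beta$ lie in $\mathbb Z[H_T]$ and satisfy $a\cdot[V]_T=a'$. Then for all $\xi\in R(G)$ and $t\in T_{\sr}(F)$,
\[
\sum_{\beta\in H_T}a_\beta\,\Theta_{T_V\xi}(j_\beta t)=\sum_{\beta\in H_T}a'_\beta\,\Theta_\xi(j_\beta t).
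\]
\end{proposition}

\begin{proof}
Choose Haar measures on $G(F)$ and $T(F)$ for which open pro-$p$ subgroups have volume in $p^{\mathbb Z}$. For $\beta\in H_T$, the conjugates of $j_\beta U$ form an open set isomorphic to $G(F)/j_\beta T(F)\times U$. Fix an open pro-$p$ subgroup $J\subseteq G(F)$ and let $\bar J$ be its image in $G(F)/j_\beta T(F)$. Put
\[
f_\beta=\vol(\bar J)^{-1}1_{\bar J\times U},\qquad f=\sum a_\beta f_\beta,\qquad f'=\sum a'_\beta f_\beta .
\]
These functions take values in $\mathbb Z[1/p]$. By the Weyl integration formula, $\tr(f_\beta\mid\xi)=\int_U|D(t)|\Theta_\xi(j_\beta t)\,dt$. As $U$ may be any small neighbourhood of $t$, it suffices to prove
\begin{equation}\label{eq:traces}
\tr(f\mid T_V\xi)=\tr(f'\mid\xi).
\end{equation}

\emph{Torsion coefficients.} Let $\mathcal A$ be ULA on $\Bun_G$ with coefficients in $\Lambda=\mathcal O_E/\ell^k$. For every $\beta\in B(T)$, view $\iota_\beta^*\cc(\mathcal A)$ as a linear form by (C2), and let $c_\beta(\mathcal A)\in\Lambda$ be its value on $1_U$.

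The stack $\In(\Bun_G)_U$ maps into $[L_{\sr}/L]$. By (C3) and Lemma \ref{lem:local}, the restriction of $\cc(\mathcal A\boxtimes\mathcal S_V)$ to the component $\lambda$ of $\In(\mathcal H)_U$ is $\dim V[\lambda]\cdot\In(h_1)^*\cc(\mathcal A)$. Push forward along $\In(h_2)$. By (C1) and Lemma \ref{lem:inertia},
\begin{equation}\label{eq:convolution}
c_\beta(T_V\mathcal A)=\sum_\lambda\dim V[\lambda]\;c_{\beta+\bar\lambda}(\mathcal A)\qquad(\beta\in B(T)).
\end{equation}
Hence $\sum a_\beta c_\beta(T_V\mathcal A)=\sum a'_\beta c_\beta(\mathcal A)$.

For $\beta\in H_T$, (C1) and (C2) give $c_\beta(\mathcal A)=\tr(f_\beta\mid i_1^*\mathcal A)$. Indeed, put $T_1=j_\beta^{-1}(J)$. Both sides equal $\vol(T_1)^{-1}$ times the integral of $\cc(\mathcal A)$ over the \'etale chart $[(\bar J\times U)/J]=[U/T_1]$. The same holds for $T_V\mathcal A$, so
\[
\tr(f\mid i_1^*T_V\mathcal A)=\tr(f'\mid i_1^*\mathcal A).
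\]

\emph{Integral representations.} Suppose that $\xi$ has an admissible $\mathcal O_E$-lattice $\rho$. By (F1) and (F2), $i_1^*T_Vi_{1!}\rho$ is an admissible complex whose formation commutes with extension of scalars. Both sides of \eqref{eq:traces} therefore lie in $\mathcal O_E$. They are congruent modulo every $\ell^k$ by the previous step, so they are equal.

\emph{The general case.} By (H4) we may take $\xi=i_M^G(\sigma\otimes\psi)$ with $\sigma$ integral. Let $\mathcal R$ be the coordinate ring of the torus of unramified characters of $M(F)$. The universal family $i_M^G(\sigma\otimes\mathcal R)$ is admissible over $\mathcal R$. By (F1) and (F2) with coefficients in $\mathcal R$, both sides of \eqref{eq:traces} are regular functions of $\psi$. They agree when $\psi$ takes unit values, and such $\psi$ are Zariski dense.
\end{proof}

\subsection{Exact equi-distribution of weight multiplicities}

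Let $\rho$ be the half sum of the positive roots of $\widehat G$. The simply connected cover of $\Gad$ has an irreducible representation $V_{(n_G-1)\rho}$. Put
\[
\mathbb V:=\operatorname{End}\bigl(V_{(n_G-1)\rho}\bigr),\qquad d_G:=\dim\mathbb V,\qquad\mathbb S_G:=T_{\mathbb V}:R(G)\to R(G).
\]
The center acts trivially on $\mathbb V$, so $\mathbb V$ is a self-dual representation of $\Gad$.

\begin{lemma}\label{lem:equi}
For every maximal torus $T$ and every $\beta\in H_T$, we have $e^\beta[\mathbb V]_T=[\mathbb V]_T$. If $T$ is elliptic, then $[\mathbb V]_T=d_G|H_T|^{-1}\sum_{\beta\in H_T}e^\beta$.
\end{lemma}

\begin{proof}
By the Weyl character and denominator formulas, $V_{(n_G-1)\rho}$ has character $\prod_{\alpha>0}(e^{n_G\alpha/2}-e^{-n_G\alpha/2})/(e^{\alpha/2}-e^{-\alpha/2})$. Multiplying by the dual character gives
\[
[\mathbb V]_T=\prod_{\alpha\in\widehat\Phi}\bigl(1+e^{\bar\alpha}+\dots+e^{(n_G-1)\bar\alpha}\bigr).
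\]
By Lemma \ref{lem:HT}, $H_T$ is generated by certain $\bar\alpha$ with $n_G\bar\alpha=0$. Each such $\bar\alpha$ fixes its own factor, and hence the product. If $T$ is elliptic, all $\bar\alpha$ lie in $H_T$. Then $[\mathbb V]_T$ is an invariant element of $\mathbb Z[H_T]$ whose coefficients sum to $d_G$.
\end{proof}

\begin{theorem}\label{thm:hecke}
The operator $\mathbb S_G$ preserves each $R(G)_\varphi$. For every $\xi\in R(G)$, the character of $\mathbb S_G\xi$ is a stable distribution, and it equals $d_G\Theta_\xi^{\st}$ on $G(F)_{\el}$.
\end{theorem}

\begin{proof}
The first claim follows from (F2). For stability, apply Proposition \ref{prop:relation} with $a=e^\beta-1$ and $a'=0$, and then Corollary \ref{cor:stable}. For elliptic $T$, apply it with $a=1$ and $a'=[\mathbb V]_T$.
\end{proof}

\begin{corollary}\label{cor:Fu}
If $\varphi$ is elliptic and $\pi\in\Pi^{\FS}_\varphi(G)$, then $\Theta_{\pi_0}$ is a stable distribution in every characteristic.
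\end{corollary}

\begin{proof}
Tensoring the regular representation of $S_\varphi/Z(\widehat G)^\Gamma$ with $\mathbb V$ gives $d_G$ copies of it. As in \cite[Proposition 4.1.2 and Lemma 4.2.2]{Fu}, it follows that $T_{\mathbb V}i_{1!}\pi_0\cong(i_{1!}\pi_0)^{\oplus d_G}$. So $d_G[\pi_0]=\mathbb S_G[\pi_0]$ is stable.
\end{proof}

\subsection{The elliptic pairing}\label{sec:pairing}

Fix a unitary character $\omega$ of $Z$, and a Haar measure on $G(F)/Z$ that is rational on compact open subgroups. For $g\in G(F)_{\el}$ put $O_g(f)=\int_{G(F)/Z}f(x^{-1}gx)\,dx$. The class of $g$ is closed and its centralizer is compact modulo $Z$. So $g$ has finitely many fixed points on $G(F)/JZ$ for any compact open subgroup $J$, and it stabilizes finitely many cells of $\mathcal B$.

For class functions on $G(F)_{\el}$ that transform by $\omega$, put
\[
\langle\alpha,\alpha'\rangle=\sum_T\frac1{|N_{G(F)}(T)/T(F)|}\int_{T(F)/Z}|D(t)|\,\alpha(t)\overline{\alpha'(t)}\,dt .
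\]
Here $T$ runs over the conjugacy classes of elliptic maximal tori, and $\vol(T(F)/Z)=1$. Stable conjugation of tori preserves $|D(t)|\,dt$. Therefore $\alpha\mapsto\alpha^{\st}$ is an orthogonal projection of the resulting Hilbert space.

For irreducible $\pi$ with central character $\omega$, the Euler--Poincar\'e function of \cite[\S III.4]{SS} is
\[
f_\pi(g)=\sum_{c\in G(F)\backslash\mathcal B}\frac{(-1)^{\dim c}}{\vol(G_c/Z)}\,1_{G_c}(g)\,\epsilon_c(g)\,\overline{\tr(g\mid\pi^{U_c})},
\]
where $c$ runs over representatives of the orbits of cells. The chain complex of $\mathcal B$ with coefficients $\pi^{U_c}$ is a projective resolution of $\pi$ among representations with central character $\omega$. So, for $\pi'$ of finite length in that category,
\begin{equation}\label{eq:EP}
\tr\pi'(f_\pi)=\sum_i(-1)^i\dim\operatorname{Ext}^i_\omega(\pi,\pi').
\end{equation}
If $\sigma$ is a discrete series representation and $\tau$ is irreducible tempered, the higher Ext groups vanish \cite{Mey}. With the Plancherel formula \cite{Wal}, this gives
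\begin{equation}\label{eq:pseudo}
\tr\tau(f_\sigma)=\delta_{\sigma\tau},\qquad f_\sigma(1)=\deg(\sigma)>0 .
\end{equation}

\begin{lemma}\label{lem:orth}
The orbital integrals of $f_\pi$ are $\overline{\Theta_\pi}$ on $G(F)_{\el}$ and zero on the rest of $G(F)_{\sr}$. Moreover $\tr\pi'(f_\pi)=\langle\Theta_{\pi'},\Theta_\pi\rangle$, with absolute convergence. In particular $\langle\Theta_\pi,\Theta_\pi\rangle<\infty$.
\end{lemma}

\begin{proof}
For elliptic $g$, unfolding shows that $\overline{O_g(f_\pi)}$ is the sum \eqref{eq:MS} taken over all cells stabilized by $g$. This is $\lim\theta_n(g)=\Theta_\pi(g)$, by Lemma \ref{lem:stationary}.

Next let $M\ne G$, and let $\psi$ vary in the identity component of the group of unramified characters of $M(F)$ trivial on $Z$. For $\pi'=i_M^G(\sigma\otimes\psi)$, the number \eqref{eq:EP} is an integer and a regular function of $\psi$, so it is constant. It vanishes for general $\psi$, because the cuspidal supports then differ. By (H1), the non-elliptic orbital integrals vanish. The remaining claims follow from Theorem \ref{thm:L1} and the Weyl integration formula.
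\end{proof}

The next lemma replaces the theory of Shalika germs, which is not available in small characteristic.

\begin{lemma}\label{lem:identity}
Let $f$ be a locally constant function on $G(F)$ with compact support modulo $Z$. If its elliptic stable orbital integrals vanish, then $f(1)=0$.
\end{lemma}

\begin{proof}
Elliptic maximal tori exist, for instance because the Steinberg character has norm $1$. Let $T$ be one. We first show that if $h\in C_c^\infty(G(F),\mathbb Q)$ and $h(1)=0$, then the rational numbers $O_t(h)$ tend to $0$ $p$-adically as $t\to1$ in $T_{\sr}(F)$.

We may assume that $h$ has integer values. Let $J$ be a compact open subgroup whose conjugation action fixes $h$. Then
\[
O_t(h)=\vol(JZ/Z)\sum_{x\in G(F)/JZ}h(x^{-1}tx).
\]
Given $k$, choose $t_0$ in an open pro-$p$ subgroup of $T(F)$ such that $t_0^{p^k}$ is strongly regular. The summand is constant on the orbits of $t_0$, whose sizes are powers of $p$. Points in orbits of size at most $p^k$ are fixed by $t_0^{p^k}$, so there are finitely many of them. For $t$ near $1$ each of these contributes $h(1)=0$. The sum is then divisible by $p^k$, as required.

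Now suppose $f(1)\ne0$. The Euler--Poincar\'e function $f_{\mathbf 1}$ of the trivial representation has rational values, and its elliptic orbital integrals equal $1$. Choose a $\mathbb Q$-linear map $\phi:\mathbb C\to\mathbb Q$ with $\phi(f(1))=f_{\mathbf 1}(1)$. Let $h$ be the restriction of $f_{\mathbf 1}-\phi\circ f$ to the common kernel of the unramified characters, extended by zero. Then $h$ has compact support and $h(1)=0$. For $t$ near $1$ we have $\sum_{\beta\in H_T}O_{j_\beta t}(h)=|H_T|$. This contradicts the first step, applied to the tori $j_\beta T$.
\end{proof}

\subsection{A stable character containing a given representation}

\begin{theorem}\label{thm:occurs}
For every $\pi\in\Pi^{\FS}_\varphi(G)$ there is a stable $\eta\in R(G)_\varphi$ whose coefficient $[\eta:\pi]$ is positive. If $\pi$ is tempered, $\eta$ can be taken to be a combination of tempered representations.
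\end{theorem}

\begin{proof}
Suppose first that $\pi$ is tempered. Then $\pi$ is a summand of $i_M^G\sigma$ for a discrete series representation $\sigma$, and the pair $(M,\sigma)$ is unique up to conjugacy \cite[Proposition III.4.1]{Wal}. Let $\omega$ be the central character of $\sigma$. Put
\[
\eta_M:=(\mathbb S_M\sigma)^t,\qquad\eta:=i_M^G\eta_M .
\]
By Theorem \ref{thm:hecke}, Lemma \ref{lem:operations} and (F3), $\eta$ is a stable tempered element of $R(G)_\varphi$. Moreover $\eta_M$ has central character $\omega$, and $\Theta_{\eta_M}=d_M\Theta_\sigma^{\st}$ on $M(F)_{\el}$. For a discrete series representation $\sigma'$ of $M(F)$ with central character $\omega$, \eqref{eq:pseudo} and Lemma \ref{lem:orth} give
\[
[\eta_M:\sigma']=\tr\eta_M(f_{\sigma'})=d_M\langle\Theta_\sigma^{\st},\Theta_{\sigma'}\rangle .
\]

Let $X$ be the finite set of $N_{G(F)}(M)$-conjugates of $\sigma$ with central character $\omega$, and put $\alpha=\sum_{\sigma'\in X}\Theta_{\sigma'}$. The stabilizer of $\omega$ in $N_{G(F)}(M)$ acts transitively on $X$, preserves the pairing, and commutes with stable averaging. Hence
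\[
\langle\Theta_\sigma^{\st},\alpha\rangle=|X|^{-1}\langle\alpha^{\st},\alpha\rangle=|X|^{-1}\langle\alpha^{\st},\alpha^{\st}\rangle .
\]
By the uniqueness of $(M,\sigma)$, the only constituents of $\eta_M$ whose induction contains $\pi$ are those in $X$. All of these have the same induction in $R(G)$. So
\[
[\eta:\pi]=[i_M^G\sigma:\pi]\cdot\frac{d_M}{|X|}\,\langle\alpha^{\st},\alpha^{\st}\rangle .
\]
The function $f=\sum_{\sigma'\in X}f_{\sigma'}$ has elliptic orbital integrals $\bar\alpha$, and $f(1)>0$ by \eqref{eq:pseudo}. Lemma \ref{lem:identity} shows that the locally constant function $\alpha^{\st}$ is non-zero on $M(F)_{\el}$. Thus $[\eta:\pi]>0$.

In general, let $\pi$ be the Langlands quotient attached to $(\tau,\nu)$. Let $\eta_\tau\in R(M_\nu)$ be the tempered element just constructed for $\tau$. Then $\eta=i_{M_\nu}^G(\eta_\tau\otimes\nu)$ is stable and lies in $R(G)_\varphi$. By (H3), $[\eta:\pi]=[\eta_\tau:\tau]>0$.
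\end{proof}

With Corollary \ref{cor:stable}, this proves Theorem \ref{thm:main}(1).

\subsection{The stable Bernstein center}\label{sec:center}

\begin{theorem}\label{thm:span}
The stable subspace of $R(G)_{\mathbb C}$ is spanned by the elements $i_M^G\mathbb S_M\sigma$, where $M$ is a Levi subgroup and $\sigma$ is irreducible. In particular, the $\varphi$-component of a stable element is stable.
\end{theorem}

\begin{proof}
We first note that $\xi\in R_{\ind}$ whenever $\Theta_\xi$ vanishes on $G(F)_{\el}$. To see this, we may assume that $\xi$ has a central character. If $f$ has trace zero on $R_{\ind}$, its non-elliptic orbital integrals vanish by (H1). Then $\tr\xi(f)=0$ by Theorem \ref{thm:L1}. So $\xi\in R_{\ind}$ by (H2).

Now let $\xi$ be stable. By Theorem \ref{thm:hecke}, $\xi'=\xi-d_G^{-1}\mathbb S_G\xi$ is stable and its character vanishes on $G(F)_{\el}$. Hence $\xi'=\sum_Pc_P\,i_M^Gr_P\xi'$ by (H2). Each $r_P\xi'$ is stable by Lemma \ref{lem:operations}, so the first claim follows by induction on $\dim G$. The second follows because each $i_M^G\mathbb S_M\sigma$ lies in a single $R(G)_\varphi$.
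\end{proof}

\begin{lemma}\label{lem:density}
If $f\in C_c^\infty(G(F))$ has trace zero on every stable element of $R(G)_{\mathbb C}$, then $f$ is unstable.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:operations}(1) and induction, the constant terms of $f$ along proper parabolic subgroups are unstable. By parabolic descent, the non-elliptic stable orbital integrals of $f$ vanish.

Let $\omega$ be unitary. Let $\alpha$ be a locally constant, stably invariant function on $G(F)_{\el}$ that transforms by $\omega$ and has compact support modulo $Z$ and conjugation. We claim that $\alpha$ is the restriction of a virtual character.

Write $\bar\alpha(g)=O_g(h)$, where $h$ transforms by $\omega^{-1}$ and has support in $G(F)_{\el}$ that is compact modulo $Z$. For irreducible $\pi$ with central character $\omega$ we have $\langle\Theta_\pi,\alpha\rangle=\tr\pi(h)$. This vanishes outside finitely many Bernstein components. On $G(F)_{\el}$, the characters in these components span a finite-dimensional space by (H2). This space is orthogonal to the characters in the other components, by \eqref{eq:EP} and Lemma \ref{lem:orth}. Let $\Theta_\xi$, with $\xi=\sum a_i\pi_i$, be the orthogonal projection of $\alpha$ onto it. Then $h-\sum\bar a_if_{\pi_i}$ has trace zero on all irreducible representations with central character $\omega$. By (H1) and Lemma \ref{lem:orth}, $\alpha=\Theta_\xi$ on $G(F)_{\el}$. This proves the claim.

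The element $\mathbb S_G\xi$ is stable, and its character is $d_G\alpha$ on $G(F)_{\el}$. Its trace on $f$ is zero, and the non-elliptic classes contribute nothing to that trace. So $\int_{G(F)_{\el}}\alpha f=0$. Varying $\alpha$ and $\omega$, and using Fourier inversion on $Z$, we see that the elliptic stable orbital integrals of $f$ vanish as well.
\end{proof}

\begin{theorem}\label{thm:center}
Let $z$ be an element of the Bernstein center of $G(F)$ that is constant on each Fargues--Scholze packet, for example an excursion operator. Then $z*f$ is unstable whenever $f$ is, and $z$ is a stable distribution.
\end{theorem}

\begin{proof}
Let $f$ be unstable and let $\xi=\sum_\varphi\xi_\varphi$ be stable. By Theorem \ref{thm:span} and Corollary \ref{cor:stable},
\[
\tr\xi(z*f)=\sum_\varphi z(\varphi)\tr\xi_\varphi(f)=0 .
\]
So $z*f$ is unstable by Lemma \ref{lem:density}. The function $f^\vee(g)=f(g^{-1})$ is also unstable. Lemma \ref{lem:identity} therefore gives $z(f)=(z*f^\vee)(1)=0$.
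\end{proof}

\end{document}
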